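\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\p{\partial}
\def\R{\mathbb{R}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\G{\mathcal{G}}
\def\J{\mathcal{J}}
\def\M{\mathcal{M}}
\def\V{\mathcal{V}}
\def\eps{\epsilon}
\def\la{\lambda}
\def\om{\omega}
\def\div{{\rm div}\,}
\def\curl{{\rm curl}\,}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}
\title{Global Stability of Smooth Subsonic Flows to the Undamped Euler--Poisson System with a Nonconstant Ion Background}
\author{Claude}
\date{Autonomous unpublished manuscript}
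\maketitle

\begin{abstract}
We study the three-dimensional Euler--Poisson system for electrons, without relaxation or viscosity, when the ion density is not constant. We prove that small smooth irrotational and neutral perturbations of steady subsonic flows exist for all time, decay like free Klein--Gordon waves, and scatter. This extends Guo's theorem for a constant ion density to two classes of backgrounds. The first consists of streams of any subsonic speed through a weak localized inhomogeneity. The second consists of equilibria and slow streams for repulsive inhomogeneities of arbitrary amplitude, which include all radially nonincreasing ones if the adiabatic exponent is at least $2$. More generally, the result holds for every localized subsonic flow that satisfies a polynomial resolvent bound. The starting point is the cancellation which makes the steady elliptic system for the velocity potential and the electrostatic potential coercive. We turn it into a positive conserved energy for the linearized evolution, which controls both the high derivatives and the resolvent.
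\end{abstract}

\begin{center}
\begin{minipage}{5.2in}
Mathematics Subject Classifications 2020: 35Q35, 35B35, 35B40, 76N10, 76X05.\\
Key words: Euler--Poisson system, nonconstant ion density, subsonic flows, global smooth solutions, dispersive estimates.
\end{minipage}
\end{center}

\section{Introduction and main results}

We consider an inviscid electron fluid moving in $\R^3$ through a background of fixed ions. It obeys the Euler--Poisson system
\begin{equation}\label{EP}
\begin{cases}
\p_t\rho+\div(\rho u)=0,\\
\p_t(\rho u)+\div(\rho u\otimes u)+\nabla P(\rho)=\rho\nabla\Phi,\\
\Delta\Phi=\rho-b(x),
\end{cases}
\end{equation}
where $\rho$, $u$ and $\Phi$ are the density, the velocity and the electrostatic potential, and $b>0$ is the ion density. The pressure $P$ is smooth on $(0,\infty)$, with $P'>0$. The sound speed and the enthalpy are
\[
c(\rho)=\sqrt{P'(\rho)},\qquad h(\rho)=\int_1^\rho\frac{P'(s)}{s}\,ds .
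\]
We assume that $b$ has a positive limit at infinity, and choose the units so that this limit is $1$ and $P'(1)=1$.

For the compressible Euler equations, small smooth disturbances of a constant state can form singularities in finite time \cite{Sideris}. Guo \cite{Guo} discovered that the electric field prevents this: if $b\equiv1$, then small irrotational neutral perturbations of the constant equilibrium of \eqref{EP} stay smooth for all time. Germain, Masmoudi and Pausader \cite{GMP} removed the neutrality condition. The two-dimensional problem was solved by Ionescu and Pausader \cite{IP} and by Li and Wu \cite{LW}, and a one-dimensional problem by Guo, Han and Zhang \cite{GHZ}. In all these works the ion density is constant, so that the linearized system is a Klein--Gordon equation with constant coefficients.

For nonconstant $b$, the known stability theorems rely on dissipation. Guo and Strauss \cite{GS} and Nishibata and Suzuki \cite{NS} treated general doping profiles in the semiconductor model, which contains a relaxation term. In the one-dimensional result of Luo, Rauch, Xie and Xin \cite{LRXX} the dissipation is supplied by a transonic shock. An inhomogeneity can matter a great deal when there is no dissipation: for the one-dimensional pressureless system, Rozanova \cite{Roz} showed that a nonconstant ion density makes small oscillations blow up.

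Steady subsonic flows of the undamped system are better understood. Bae, Duan and Xie \cite{BDX16} found that the coupling terms in the linearized elliptic system for the velocity potential and the electrostatic potential cancel in the energy estimate. Flows with vorticity were constructed in \cite{BDX14,BW,Weng}. Weng, Yang and Zhang \cite{WYZ} showed that the cancellation survives around spiral flows in a concentric cylinder, and obtained structural stability with no smallness condition on the background. More recently, Bae, Duan and Xie \cite{BDX26} used it to prove global uniqueness of subsonic flows in a nozzle. These results concern the steady equations only. To our knowledge, it has been open whether Guo's theorem holds for any nonconstant ion density, even a small perturbation of a constant.

We now describe the steady flows to be studied. Write $\jp{x}=(1+|x|^2)^{1/2}$ and $H^\infty=\bigcap_lH^l(\R^3)$.

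\begin{definition}\label{def-bg}
A \emph{background flow} with far field velocity $U\in\R^3$, $|U|<1$, is a smooth steady solution $(\bar\rho,\bar u,\bar\Phi)$ of \eqref{EP} such that $\bar\rho>0$, $\curl\bar u=0$, $|\bar u|<c(\bar\rho)$, and
\begin{equation}\label{bg-decay}
|\p^\nu(\bar\rho-1,\bar u-U)(x)|\le C_\nu\jp{x}^{-12/5}\quad\text{for every multi-index }\nu .
\end{equation}
\end{definition}

The first proposition provides the equilibria. Its proof is standard.

\begin{proposition}\label{prop-eq}
Let $b>0$ and $b-1\in C_c^\infty(\R^3)$. There is a unique $\rho_e>0$, with $\rho_e-1$ in the Schwartz class, such that $\Delta h(\rho_e)=\rho_e-b$. Thus $(\rho_e,0,h(\rho_e))$ is a background flow. If $b$ is radially nonincreasing, then so is $\rho_e$.
\end{proposition}

\begin{proof}
Let $I=[h(\min b),h(\max b)]$. Extend $h^{-1}|_I$ to a smooth function $g$ on $\R$ whose derivative lies between two positive constants. The strictly convex functional $\int\big(\frac12|\nabla\Phi|^2+\int_0^\Phi(g(s)-b)\,ds\big)dx$ has a minimizer in $H^1$. It is smooth, tends to zero at infinity, and solves $\Delta\Phi=g(\Phi)-b$. By the maximum principle $\Phi$ takes its values in $I$ and decays exponentially, and by interior estimates so do its derivatives decay. Set $\rho_e=g(\Phi)$. Uniqueness also follows from the maximum principle.

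If $b$ is radial, then $\Phi$ is radial by uniqueness, so $\p_1\Phi=0$ on $\{x_1=0\}$. If $b$ is also nonincreasing, then $(-\Delta+g'(\Phi))\p_1\Phi=\p_1b\le0$ in $\{x_1>0\}$, and hence $\p_1\Phi\le0$ there.
\end{proof}

We call such an ion density $b$ \emph{repulsive} if its equilibrium satisfies
\begin{equation}\label{repulsive}
x\cdot\nabla\rho_e\le0,\qquad x\cdot\nabla\big(h'(\rho_e)\big)<2h'(\rho_e)\qquad\text{in }\R^3 .
\end{equation}
This is not a smallness condition. If $h''\ge0$, as for $P=\rho^\gamma/\gamma$ with $\gamma\ge2$, then every radially nonincreasing $b$ is repulsive by Proposition \ref{prop-eq}. For an arbitrary pressure law, take a smooth nonincreasing $\varrho$ that is constant on $(-\infty,0]$ and equal to $1$ on $[1,\infty)$. Put $\rho_e=\varrho(\delta\log|x|)$ and $b=\rho_e-\Delta h(\rho_e)$. For small $\delta$ this gives repulsive densities of any amplitude.

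A \emph{reference pair} $(b^0,U^0)$ is one of the following.
\begin{itemize}
\item[(I)] $b^0\equiv1$ and $|U^0|<1$. The reference flow is the uniform stream $(1,U^0,0)$.
\item[(II)] $b^0$ is repulsive and $U^0=0$. The reference flow is the equilibrium of Proposition \ref{prop-eq}.
\end{itemize}
Let $Z$ be the Banach algebra with norm $\|f\|_Z=\|f\|_{H^5}+\|\jp{x}^{5/2}f\|_{W^{3,8}}$. The second proposition, proved in Section \ref{sec-energy}, provides moving flows without symmetry.

\begin{proposition}\label{prop-flow}
For each reference pair there is $\delta_0>0$ such that, whenever
\begin{equation}\label{near}
b-1\in H^\infty,\qquad \|b-b^0\|_Z+|U-U^0|\le\delta_0,
\end{equation}
the system \eqref{EP} has a background flow with far field velocity $U$. The components of $(\bar\rho-1,\bar u-U)$ depend continuously in $Z$ on $(b-1,U)\in Z\times\R^3$, and the flow at $(b^0,U^0)$ is the reference flow.
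\end{proposition}

Our main result, Theorem \ref{main}, is that all these flows are globally stable once $\delta_0$ is small enough. Small irrotational neutral perturbations form no shocks, decay in $L^8$ at the free rate $t^{-9/8}$, and scatter. We deduce this from Theorem \ref{criterion}, which gives the same conclusion for any background flow, of any size, that satisfies a polynomial resolvent bound.

Two obstacles separate these results from \cite{Guo}. First, spatial derivatives do not commute with the linearized operator, so the usual $H^N$ estimate allows exponential growth, however small $\nabla b$ is. Second, the linearized operator is nonlocal and has a variable principal part, so the Duhamel expansion around the constant state loses a derivative at every step. The coercive form of \cite{BDX16,WYZ} is used against both. We extend it to an exactly conserved energy of the linearized evolution. Applied to time derivatives, this energy gives an $H^N$ estimate without linear growth. Its positivity also supplies the sign needed in a commutator estimate for the resolvent.

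The other tools are adapted from earlier work. They are Shatah's normal form \cite{Shatah} as used by Guo, Mourre's differential inequality \cite{Mourre} and its version for weakly conjugate operators \cite{BM}, and the use of Wiener's lemma in dispersive estimates, as in Beceanu and Goldberg \cite{BG}.

In Section \ref{sec-energy} we introduce the energy and rewrite the system in terms of it. Section \ref{sec-stab} states the main theorems and derives global stability from the resolvent bound. Section \ref{sec-res} proves that bound for the flows of Proposition \ref{prop-flow}.

\section{The coercive energy and the reformulation of the system}\label{sec-energy}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2$, and $H^l_s=\jp{x}^{-s}H^l$. Spaces are complexified when resolvents appear. Let $|D|=(-\Delta)^{1/2}$, $\jp{D}=(1-\Delta)^{1/2}$ and $R=\nabla|D|^{-1}$. Then $R^*=-|D|^{-1}\div$ and $R^*R=I$.

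A \emph{Mikhlin multiplier} is a Fourier multiplier whose symbol satisfies $|\p^\nu q(\xi)|\le C_\nu|\xi|^{-|\nu|}$ for all $\nu$. By the theory of Muckenhoupt weights \cite[Chapter V]{Stein}, it is bounded on $\jp{x}^{-s}W^{l,p}$ for $1<p<\infty$ and $-3/p<s<3-3/p$. In particular it is bounded on $W^{l,p}$, on $Z$, and on $H^l_s$ for $|s|<3/2$.

Fix a background flow and put $\bar c=c(\bar\rho)$. The linearized steady equations for the perturbations $\psi$ and $\Psi$ of the two potentials are
\[
\begin{cases}
\div\big(\bar\rho\nabla\psi-\frac{\bar\rho}{\bar c^2}(\bar u\cdot\nabla\psi)\bar u\big)+\div\big(\frac{\bar\rho}{\bar c^2}\Psi\bar u\big)=0,\\[2pt]
\Delta\Psi+\frac{\bar\rho}{\bar c^2}\bar u\cdot\nabla\psi-\frac{\bar\rho}{\bar c^2}\Psi=0 .
\end{cases}
\]
When they are tested with $(\psi,\Psi)$, the two terms $\frac{\bar\rho}{\bar c^2}\Psi\,\bar u\cdot\nabla\psi$ cancel. What remains is the coercive form of \cite{BDX16,WYZ},
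\[
\int\bar\rho\Big(|\nabla\psi|^2-\frac{(\bar u\cdot\nabla\psi)^2}{\bar c^2}\Big)+\frac{\bar\rho}{\bar c^2}\Psi^2+|\nabla\Psi|^2\,dx .
\]
For an unsteady irrotational flow, set
\[
n=\rho-\bar\rho,\qquad v=u-\bar u,\qquad E=\nabla(\Phi-\bar\Phi),\qquad y=(n,v).
\]
In the steady problem $\Psi$ equals the linearized Bernoulli function $h'(\bar\rho)n+\bar u\cdot v$. In the unsteady problem the two differ, and we use the Bernoulli function in the term of order zero. Since $\bar\rho/\bar c^2=1/h'(\bar\rho)$, the result is
\begin{equation}\label{energy}
\begin{split}
&\int\bar\rho\Big(|v|^2-\frac{(\bar u\cdot v)^2}{\bar c^2}\Big)+\frac{\bar\rho}{\bar c^2}\big(h'(\bar\rho)n+\bar u\cdot v\big)^2+|E|^2\,dx\\
&\qquad=\int\mathbb{A}y\cdot y+|E|^2\,dx,\qquad
\mathbb{A}(x)=\begin{pmatrix}h'(\bar\rho)&\bar u^t\\ \bar u&\bar\rho I_3\end{pmatrix}.
\end{split}
\end{equation}
The matrix $\mathbb{A}$ is uniformly positive definite because the flow is subsonic. Let $\mathbb{A}_0$ be its limit at infinity. Then $V=\mathbb{A}-\mathbb{A}_0$ obeys the bounds \eqref{bg-decay}.

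The perturbation satisfies
\begin{equation}\label{pert}
\begin{cases}
\p_tn+\div(\bar\rho v+n\bar u+nv)=0,\\
\p_tv+\nabla\big(h(\bar\rho+n)-h(\bar\rho)+\bar u\cdot v+\frac12|v|^2\big)=E,\\
\div E=n,\qquad\curl E=\curl v=0 .
\end{cases}
\end{equation}
Introduce the pair of scalars $w=(\alpha,\beta)=(-\jp{D}R^*E,\,R^*v)$. Then
\[
y=Tw:=\big(|D|\jp{D}^{-1}\alpha,\,R\beta\big),\qquad E=-R\jp{D}^{-1}\alpha,\qquad \|w\|^2=\|y\|^2+\|E\|^2 .
\]
Since $\alpha=|D|\jp{D}^{-1}n-\jp{D}^{-1}R^*E$, the norms of $w$ and of $(n,v,E)$ in $W^{l,p}$ are equivalent for $1<p<\infty$. Define
\[
\A=T^*\mathbb{A}T+\begin{pmatrix}\jp{D}^{-2}&0\\0&0\end{pmatrix},\qquad
\J=\jp{D}\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad L=\J\A .
\]
The energy \eqref{energy} equals $(\A w,w)$, and \eqref{pert} is equivalent to
\begin{equation}\label{weq}
\p_tw=Lw+\J T^*F(x,Tw),
\end{equation}
where
\[
F(x,y)=\Big(\tfrac12|v|^2+h(\bar\rho+n)-h(\bar\rho)-h'(\bar\rho)n,\ nv\Big).
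\]
The matrix $D_yF$ is symmetric. Replacing $\mathbb{A}$ by $\mathbb{A}_0$ gives the operators
\[
\A_0=\begin{pmatrix}1&U\cdot\nabla\jp{D}^{-1}\\-U\cdot\nabla\jp{D}^{-1}&1\end{pmatrix},\qquad L_0=\J\A_0=\J-U\cdot\nabla .
\]
Thus $\A=\A_0+T^*VT$ and $L=L_0+\V$, where $\V=\J T^*VT$. The group $e^{tL_0}$ is the Klein--Gordon flow composed with a translation.

\begin{lemma}\label{lem-A}
For every background flow the following hold.
\begin{itemize}
\item[(i)] $\A$ is bounded and self-adjoint on $L^2$, and $(\A w,w)\ge c_0\|w\|^2$ for some $c_0>0$.
\item[(ii)] For integers $l\ge0$ and $|s|<3/2$, the maps $\A:H^l_s\to H^l_s$ and $L:H^{l+1}_s\to H^l_s$ are isomorphisms.
\item[(iii)] $L$, with domain $H^1$, generates a group that preserves $(\A w,w)$. For $\Re\la\ne0$ the operator
\begin{equation}\label{Gdef}
\G(\la):=(\A-\la\J^{-1})^{-1}=-(\la-L)^{-1}\J
\end{equation}
is bounded on $L^2$.
\end{itemize}
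\end{lemma}

\begin{proof}
Part (i) follows from \eqref{energy}. The symbol of $\A_0$ has determinant at least $1-|U|^2$, so $\A_0^{-1}$ is a Mikhlin multiplier. The identity
\begin{equation}\label{Ainv}
\A^{-1}=\A_0^{-1}-\A_0^{-1}T^*VT\A^{-1}
\end{equation}
shows that $\A^{-1}$ is bounded on $H^0_s$ for $0\le s<3/2$, because $V$ maps $L^2$ into $H^0_s$. Negative $s$ follow by duality. Difference quotients give
\begin{equation}\label{Acomm}
\p_j\A^{-1}=\A^{-1}\p_j-\A^{-1}T^*(\p_jV)T\A^{-1},
\end{equation}
and (ii) follows by induction on $l$.

Since $\J$ is skew-adjoint, $L$ is skew-symmetric for the inner product $(\A\cdot,\cdot)$. Moreover $\Re\big((\la^{-1}\A-\J^{-1})w,w\big)=\Re(\la^{-1})(\A w,w)$. So the Lax--Milgram theorem defines $\G(\la)$ and shows that $\la-L=-\J(\A-\la\J^{-1})$ maps $H^1$ onto $L^2$. Stone's theorem gives (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-flow}]
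We look for $(\bar\rho,\bar u)=(b,U)+Tw$, with $w=(\alpha,\beta)\in Z^2$, such that
\[
\mathcal{F}(w;b,U):=T^*\Big(h(\bar\rho)+\tfrac12|\bar u|^2-\tfrac12|U|^2,\ \bar\rho\bar u-U\Big)+\big(\jp{D}^{-2}\alpha,0\big)=0 .
\]
The second component says that $\div(\bar\rho\bar u)=0$. The first says that $\bar\Phi=h(\bar\rho)+\frac12|\bar u|^2-\frac12|U|^2$ solves $\Delta\bar\Phi=\bar\rho-b$. Hence a zero of $\mathcal{F}$ is a steady irrotational flow. The reference flow corresponds to $w=0$ in case (I), and to $w=(-\jp{D}|D|h(\rho_e),0)\in Z^2$ in case (II).

Near that point $\mathcal{F}$ is a smooth map into $Z^2$, and $D_w\mathcal{F}=\A$. For the reference flow $V$ is a Schwartz function, so it maps $H^5\subset W^{3,8}$ into $Z$. By \eqref{Ainv} and Lemma \ref{lem-A}, $\A$ is an isomorphism of $Z^2$. The implicit function theorem gives a solution that depends continuously on the data. For small $\delta_0$ it has positive density and is subsonic.

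Suppose that $w\in H^l$ with $l\ge5$. Differentiating $\mathcal{F}=0$ shows that $\A\p^\nu w\in H^1$ for $|\nu|=l$. Here $\A$ is coercive and has bounded $C^1$ coefficients, so \eqref{Acomm} gives $w\in H^{l+1}$. Thus $w\in H^\infty$. Interpolating on unit balls between this and the bound $|(\bar\rho-1,\bar u-U)|\le C\jp{x}^{-5/2}$ yields \eqref{bg-decay}.
\end{proof}

\section{Global stability of smooth subsonic flows}\label{sec-stab}

In this section we state the main theorems and show that a resolvent bound implies nonlinear stability.

\subsection{Main theorems}

We prescribe the initial data
\begin{equation}\label{data}
\begin{gathered}
(\rho,u,\nabla\Phi)|_{t=0}=(\bar\rho+n_0,\ \bar u+v_0,\ \nabla\bar\Phi+E_0),\\
v_0,E_0\in H^\infty,\qquad \curl v_0=\curl E_0=0,\qquad n_0=\div E_0 .
\end{gathered}
\end{equation}

\begin{theorem}\label{main}
There is an absolute even integer $N$ with the following property. Given a reference pair, let $\delta_0>0$ be sufficiently small, let $(b,U)$ satisfy \eqref{near}, and let $(\bar\rho,\bar u,\bar\Phi)$ be the background flow of Proposition \ref{prop-flow}. Then there are $\eps_0,C>0$ such that, if the data \eqref{data} satisfy
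\begin{equation}\label{small}
\eps:=\|(n_0,v_0,E_0)\|_{H^N}+\|(n_0,v_0,E_0)\|_{W^{N,8/7}}\le\eps_0,
\end{equation}
the system \eqref{EP} has a unique global smooth solution with $(n,v,E)\in C([0,\infty);H^\infty)$. It is irrotational, and for all $t\ge0$
\begin{equation}\label{mainest}
\|(n,v,E)(t)\|_{H^N}+\jp{t}^{9/8}\|(n,v,E)(t)\|_{W^{N/2+2,8}}\le C\eps .
\end{equation}
Moreover, there is $w_+\in H^N$ such that $\|w(t)-e^{tL_0}w_+\|_{H^{N-1}}\to0$ as $t\to\infty$.
\end{theorem}

The closeness to a reference pair is used only to verify the hypothesis of the next theorem. From now on $m=\jp{x}^{-6/5}$.

\begin{theorem}\label{criterion}
Let $(\bar\rho,\bar u,\bar\Phi)$ be any background flow. Suppose that for some integer $\kappa\ge0$
\begin{equation}\label{H}
\|m\,\G(\la)\,m\|_{L^2\to L^2}\le C\jp{\la}^\kappa\qquad\text{for all }\Re\la>0 .
\end{equation}
Then the conclusions of Theorem \ref{main} hold for this flow, with $N$ depending only on $\kappa$.
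\end{theorem}

\begin{remark}
The condition $E_0\in L^{8/7}$ expresses neutrality, which is also assumed in \cite{Guo}. Admissible data include the small multiples of any $n_0\in C_c^\infty$ with $\int n_0\,dx=0$ and any $v_0=\nabla\psi_0$ with $\psi_0\in C_c^\infty$. No neutrality or sign condition is imposed on $b-b^0$. We have not tried to make $N$ small.
\end{remark}

\begin{remark}
Condition \eqref{H} excludes eigenvalues of $L$, that is, trapped plasma oscillations. We make no claim about backgrounds that have them. For a semilinear quadratic Klein--Gordon equation with a potential, that situation is studied in \cite{LP}.
\end{remark}

\subsection{The proof of Theorem \ref{criterion}}

The first three steps give the decay of $e^{tL}$. The last three treat the nonlinear problem.

\medskip
{\bf Step 1. The free resolvent.}
We use the classical Klein--Gordon estimate \cite{MSW,Brenner}
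\[
\|e^{\pm it\jp{D}}f\|_{L^8}\le C\jp{t}^{-9/8}\|f\|_{W^{3,8/7}} .
\]
Since translations preserve these norms, it gives
\begin{equation}\label{free}
\|e^{tL_0}f\|_{W^{l,8}}\le C\jp{t}^{-9/8}\|f\|_{W^{l+3,8/7}} .
\end{equation}
The symbol of $1-L_0$ has eigenvalues $1+iU\cdot\xi\mp i\jp{\xi}$. As $|U|<1$, the operator $(1-L_0)^{-1}$ is a smooth multiplier of order $-1$. As $m\in L^{8/3}$, multiplication by $m$ maps $L^2$ into $L^{8/7}$ and $L^8$ into $L^2$. Therefore
\begin{equation}\label{kernel}
\mathcal{K}(t):=-m\,e^{tL_0}(1-L_0)^{-4}\J m\quad\text{satisfies}\quad\|\mathcal{K}(t)\|_{L^2\to L^2}\le C\jp{t}^{-9/8},
\end{equation}
locally uniformly in $|U|<1$. The kernel $\mathcal{K}$ is norm continuous in $(t,U)$, since the symbol between the weights tends to zero as $|\xi|\to\infty$.

Put $\Gamma_0(\la)=-m(\la-L_0)^{-1}\J m$. Expanding the resolvent at $\la=1$ gives, for $\Re\la>0$,
\begin{equation}\label{Gamma0}
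\Gamma_0(\la)=-\sum_{j=0}^3(1-\la)^jm(1-L_0)^{-j-1}\J m+(1-\la)^4\int_0^\infty e^{-\la t}\mathcal{K}(t)\,dt .
\end{equation}
Next set
\[
\Gamma(\la)=m\G(\la)m,\qquad \tilde V=(m^{-1}T^*m)(m^{-2}V)(mTm^{-1}),\qquad\Theta(\la)=I+\Gamma_0(\la)\tilde V .
\]
The operator $\tilde V$ is bounded on $L^2$ by \eqref{bg-decay}. The resolvent identities read
\begin{equation}\label{resid}
\Theta^{-1}=I-\Gamma\tilde V,\qquad\Gamma=\Theta^{-1}\Gamma_0,\qquad m(\la-L)^{-1}=\Theta^{-1}m(\la-L_0)^{-1}.
\end{equation}
Hence \eqref{H} implies $\|\Theta(\la)^{-1}\|\le C\jp{\la}^\kappa$.

\medskip
{\bf Step 2. A quantitative Wiener lemma.}
Let $\Lambda(\om)=\int_\R e^{-i\om t}a(t)\,dt$, where $a$ takes values in the bounded operators on $L^2$. Write
\[
|\Lambda|_1=\int_\R\|a(t)\|\,dt,\qquad[\Lambda]=\sup_t\jp{t}^{9/8}\|a(t)\| .
\]
If $t=t_1+\dots+t_j$, then $\jp{t}\le j\max_i\jp{t_i}$. Consequently
\begin{equation}\label{algebra}
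|\Lambda_1\Lambda_2|_1\le|\Lambda_1|_1|\Lambda_2|_1,\qquad[\Lambda_1\Lambda_2]\le C[\Lambda_1][\Lambda_2],\qquad[\Lambda^j]\le j^3|\Lambda|_1^{j-1}[\Lambda].
\end{equation}

\begin{lemma}\label{lem-wiener}
Let $J=50\kappa+198$, and regard $\la=\mu+i\om$ as a function of $\om$. Then $[(1+\la)^{-J}\Theta(\la)^{-1}]\le C$, uniformly in $0<\mu\le1$.
\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$, and $\eta\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb{Z}}\eta(\cdot-j)=1$. For $\om_0\in\R$ and $0<\ell\le1$, put
\[
\la_0=\mu+i\om_0,\qquad\chi_\ell(\om)=\chi\Big(\frac{\om-\om_0}{\ell}\Big),\qquad\eta_\ell(\om)=\eta\Big(\frac{\om-\om_0}{\ell}\Big).
\]
By scaling, for $0\le r\le4$ and $t\ge0$,
\begin{gather*}
|(\om-\om_0)^r\chi_\ell|_1\le C\ell^r,\qquad[(\om-\om_0)^r\chi_\ell]+[\eta_\ell]\le C\ell^{-1},\\
|\chi_\ell\,(e^{-i\om t}-e^{-i\om_0t})|_1\le C\min\{1,\ell t\}\le C(\ell t)^{1/16}.
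\end{gather*}
The function $t^{1/16}\jp{t}^{-9/8}$ is integrable. So \eqref{kernel} and \eqref{Gamma0} show that $\Lambda=\chi_\ell\,\Theta(\la_0)^{-1}(\Theta(\la)-\Theta(\la_0))$ satisfies
\[
|\Lambda|_1\le C\jp{\om_0}^{\kappa+4}\ell^{1/16},\qquad[\Lambda]\le C\jp{\om_0}^{\kappa+4}\ell^{-1}.
\]

Given $j\in\mathbb{Z}$, take $\ell=c\jp{j}^{-16(\kappa+4)}$, with $c$ so small that $|\Lambda|_1\le\frac12$ whenever $|\om_0-j|\le2$. On the support of $\eta_\ell$ we have $\Theta(\la)=\Theta(\la_0)(I+\Lambda)$. Hence, by \eqref{algebra},
\[
\eta_\ell\Theta^{-1}=\eta_\ell\sum_{r\ge0}(-\Lambda)^r\,\Theta(\la_0)^{-1},\qquad[\eta_\ell\Theta^{-1}]\le C\jp{j}^{2\kappa+4}\ell^{-2}.
\]
There are $O(\ell^{-1})$ points $\om_0\in\ell\mathbb{Z}\cap[j-2,j+2]$, and their cutoffs $\eta_\ell$ add up to $1$ on $[j-1,j+1]$. Also $[\eta(\om-j)(1+\la)^{-J}]\le C\jp{j}^{-J}$. It follows that
\[
[\eta(\om-j)(1+\la)^{-J}\Theta^{-1}]\le C\jp{j}^{2\kappa+4-J}\ell^{-3}\le C\jp{j}^{-2}.
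\]
Summing over $j$ proves the lemma.
\end{proof}

{\bf Step 3. Decay for the linearized system.}

\begin{lemma}\label{lem-decay}
Let $K=J+7$. For every integer $k\ge0$ and all $t\ge0$,
\begin{equation}\label{decay}
\|e^{tL}f\|_{W^{k,8}}\le C_k\jp{t}^{-9/8}\|f\|_{W^{k+K,8/7}} .
\end{equation}
\end{lemma}

\begin{proof}
The operator $L$ maps $W^{l+1,8/7}$ into $W^{l,8/7}$, and $W^{2,8/7}\subset L^2$. Put $g=(1+L)^Jf$. By \eqref{resid}, the Laplace transform of $me^{tL}f$ is
\[
m(\la-L)^{-1}f=\sum_{j=0}^{J-1}\frac{m(1+L)^jf}{(1+\la)^{j+1}}+(1+\la)^{-J}\Theta(\la)^{-1}\,m(\la-L_0)^{-1}g .
\]
The sum is the transform of an exponentially decaying function. The factor $m(\la-L_0)^{-1}g$ is the transform of $me^{tL_0}g$, whose norm is at most $C\jp{t}^{-9/8}\|g\|_{W^{3,8/7}}$. Apply Lemma \ref{lem-wiener} on the line $\Re\la=\mu$ and let $\mu\to0$. This gives
\[
\|me^{tL}f\|\le C\jp{t}^{-9/8}\|f\|_{W^{J+3,8/7}} .
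\]
Using this for $L^lf$, together with Lemma \ref{lem-A}(ii) for $s=-6/5$, we obtain
\[
\|me^{tL}f\|_{H^l}\le C\|me^{tL}L^lf\|\le C\jp{t}^{-9/8}\|f\|_{W^{l+J+3,8/7}} .
\]
All derivatives of $m^{-1}V$ lie in $L^{8/3}$, so $\|\V w\|_{W^{k+3,8/7}}\le C\|mw\|_{H^{k+4}}$. Now \eqref{decay} follows from \eqref{free} and the formula $e^{tL}f=e^{tL_0}f+\int_0^te^{(t-s)L_0}\V e^{sL}f\,ds$.
\end{proof}

{\bf Step 4. The high order energy estimate.}
The equations for $(\rho,u)$ in \eqref{EP} form a symmetrizable hyperbolic system. The field $E$ enters them as a term of order zero, and evolves by $\p_tE=-RR^*(\rho u-\bar\rho\bar u)$, which is also of order zero. The standard local theory \cite{Kato} therefore gives a unique solution with $(n,v,E)\in C^\infty([0,t_*);H^\infty)$. It preserves the constraints in \eqref{pert}, and it continues as long as its $H^3$ norm stays small.

Fix an even integer $k\ge2K+22$, and set
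\[
N=2k-4,\qquad e(t)=\|w(t)\|_{H^N},\qquad d(t)=\|w(t)\|_{W^{k,8}}\le Ce(t).
\]
In this step and the next we work on a time interval where $e(t)$ is small.

Write $w_j=\p_t^jw$. The function $F$ vanishes to second order at $y=0$. So a space-time derivative of $F(x,y)$ of order $l$ is a sum of products of a bounded function and at least two derivatives of $y$, possibly of order zero, whose orders add up to at most $l$. If $l\le N+1$, every factor except the highest has order at most $N/2=k-2$, and we estimate those factors in $L^\infty$. Induction on $j$ in the equation $w_{j+1}=Lw_j+\J T^*\p_t^jF$ then gives
\begin{equation}\label{wj}
\|w_j-L^jw\|_{H^{N-j}}\le Ce^2\quad(j\le N),\qquad\|w_j\|_{W^{k-j,8}}\le Cd\quad(j\le k).
\end{equation}
By Lemma \ref{lem-A}(ii), $\|w_N\|$ is comparable to $e$.

Differentiating \eqref{weq} $N$ times in $t$ gives
\[
\p_tw_N=\J\big(\A(t)w_N+T^*F_N\big),\qquad\A(t)=\A+T^*D_yF(x,y)T,
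\]
where $F_N=\p_t^N\big(F(x,y)\big)-D_yF(x,y)\p_t^Ny$. No commutator with $L$ appears, because the background does not depend on time. Every factor in $F_N$ or $\nabla F_N$ has order at most $N$. By \eqref{wj} and $W^{1,8}\subset L^\infty$,
\[
\|F_N\|_{H^1}\le Cde,\qquad\|\p_t\A(t)\|_{L^2\to L^2}\le Cd .
\]
The operator $\A(t)$ is self-adjoint and uniformly coercive, and $\J$ is skew-adjoint. Thus $\mathcal{E}=(\A(t)w_N,w_N)$ is comparable to $e^2$, and
\[
\mathcal{E}'=(\p_t\A(t)\,w_N,w_N)+2(\J T^*F_N,\A(t)w_N)\le Cd\,\mathcal{E}.
\]
Gronwall's inequality yields
\begin{equation}\label{high}
e(t)\le C\eps\exp\Big(C\int_0^td(s)\,ds\Big).
\end{equation}

\medskip
{\bf Step 5. The normal form.}
Write $F(x,y)=F_2(y,y)+(g(x,n)n^2,0)$. Here $F_2$ is the symmetric bilinear map with $F_2(y,y)=(\frac12|v|^2+\frac12h''(1)n^2,nv)$, and
\[
g(x,n)=\int_0^1(1-s)\big(h''(\bar\rho+sn)-h''(1)\big)\,ds .
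\]
We remove only the constant coefficient part $Q(f_1,f_2)=\J T^*F_2(Tf_1,Tf_2)$.

Let $\Pi_\pm$ be the constant projections on $\mathbb{C}^2$ with $\J\Pi_\pm=\pm i\jp{D}\Pi_\pm$ and $\Pi_++\Pi_-=I$. For $\iota\in\{+,-\}^3$ put
\[
\phi_\iota(\xi,\zeta)=\iota_0\jp{\xi+\zeta}-\iota_1\jp{\xi}-\iota_2\jp{\zeta}.
\]
We have $(\jp{\xi}+\jp{\zeta})^2-\jp{\xi+\zeta}^2\ge1$. Permuting the three frequencies, we obtain $|\phi_\iota|\ge c(\jp{\xi}\jp{\zeta})^{-1}$ for every $\iota$.

Define the symmetric bilinear operator $\B$ by dividing the symbol of $\Pi_{\iota_0}Q(\Pi_{\iota_1}\cdot,\Pi_{\iota_2}\cdot)$ by $i\phi_\iota$ and summing over $\iota$. Since $U\cdot\nabla$ acts on $\B$ by the Leibniz rule,
\begin{equation}\label{homological}
L_0\B(w,w)-2\B(L_0w,w)=Q(w,w).
\end{equation}
The symbol $\jp{\xi+\zeta}\phi_\iota^{-1}\jp{\xi}^{-8}\jp{\zeta}^{-8}$ and its derivatives up to order four are $O(\jp{\xi}^{-2}\jp{\zeta}^{-2})$. So it belongs to $H^4(\R^6)$ and is the Fourier transform of an integrable kernel. The remaining factors of $\B$ are Mikhlin multipliers. By the inequalities of Minkowski and H\"older,
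\begin{equation}\label{bilinear}
\|\B(f_1,f_2)\|_{W^{l,r}}\le C\|f_1\|_{W^{l+8,p}}\|f_2\|_{W^{l+8,q}},\qquad\tfrac1r=\tfrac1p+\tfrac1q,\quad1<p,q,r<\infty .
\end{equation}
By \eqref{weq} and \eqref{homological}, the new unknown $\tilde w=w+\B(w,w)$ solves
\begin{equation}\label{normal}
\p_t\tilde w=L\tilde w+\mathcal{R},\qquad
\mathcal{R}=-\V\B(w,w)+2\B(\V w+\J T^*F,\,w)+\J T^*(gn^2,0).
\end{equation}
Quadratic terms remain in $\mathcal{R}$. Each of them carries a decaying coefficient, which we treat as a third factor.

Let $a=(k+N)/2=3k/2-2$, so that $k+K+9\le a\le N-2$. Interpolation between $W^{k,8}$ and $H^N$ gives
\[
\|w\|_{W^{a,16/5}}\le C(de)^{1/2}.
\]
The functions $V$, $y$ and $g(x,n)$ are bounded in $W^{a,4}\cap W^{a,\infty}$. H\"older's inequality and \eqref{bilinear} now give
\begin{gather*}
\|\B(w,w)\|_{W^{a-8,8/5}}\le Cde,\qquad\|gn^2\|_{W^{a,8/7}}\le Cde,\\
\|\V w+\J T^*F\|_{W^{a-1,16/9}}\le C(de)^{1/2}.
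\end{gather*}
Since $\frac14+\frac58=\frac9{16}+\frac5{16}=\frac78$ and $W^{2,8/5}\subset L^8$, we conclude that
\begin{equation}\label{remainder}
\|\mathcal{R}\|_{W^{k+K,8/7}}+\|\B(w,w)\|_{W^{k,8}}\le Cde .
\end{equation}
Also, \eqref{bilinear} with $p=q=16/7$ shows that $\|\tilde w(0)\|_{W^{k+K,8/7}}\le C\eps$.

\medskip
{\bf Step 6. Conclusion.}
Put $X(t)=\sup_{s\le t}\big(e(s)+\jp{s}^{9/8}d(s)\big)$. This function is continuous, and $X(0)\le C\eps$. As long as $X$ is small, Duhamel's formula for \eqref{normal}, Lemma \ref{lem-decay} and \eqref{remainder} give
\[
d(t)\le C(\eps+X(t)^2)\jp{t}^{-9/8}+CX(t)^2\int_0^t\jp{t-s}^{-9/8}\jp{s}^{-9/8}\,ds .
\]
The integral is at most $C\jp{t}^{-9/8}$, and \eqref{high} gives $e(t)\le C\eps$. Hence $X\le C\eps+CX^2$. For small $\eps_0$, a continuity argument shows that $X\le C\eps$ on $[0,t_*)$. Therefore $t_*=\infty$, and \eqref{mainest} holds because $k=N/2+2$.

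Finally, $V$ and $y$ are bounded in $W^{1,8/3}$, so $\|\p_tw-L_0w\|\le Cd(t)$. This is integrable in time. Thus $e^{-tL_0}w(t)$ converges in $L^2$ to some $w_+$. It is bounded in $H^N$, so $w_+\in H^N$ and the convergence holds in $H^{N-1}$. This proves Theorem \ref{criterion}.\qed

\section{The resolvent estimate for the background flows}\label{sec-res}

Theorem \ref{main} follows from Theorem \ref{criterion} and the next result.

\begin{theorem}\label{thm-res}
For each reference pair and all sufficiently small $\delta_0$, the flows of Proposition \ref{prop-flow} satisfy \eqref{H} with $\kappa=2$.
\end{theorem}

We study how the energy changes under dilations. Put $S=i\J^{-1}$, that is, $Sw=i\jp{D}^{-1}(-\beta,\alpha)$. This operator is bounded and self-adjoint, and $\|E\|\le\|Sw\|$. For $\Re\la>0$, set $z=i/\la$. Then
\begin{equation}\label{pencil}
\Im z>0,\qquad\G(\la)=z\,(z\A-S)^{-1}.
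\end{equation}

Let $(\mathcal{U}_\theta f)(x)=e^{-3\theta/2}f(e^{-\theta}x)$. For a parameter $\sigma\in[0,1]$, define a group of bounded operators on $L^2$ by
\[
\mathcal{D}_\theta(\alpha,\beta)=\big(e^{\sigma\theta/2}\jp{D}\,\mathcal{U}_\theta\jp{D}^{-1}\alpha,\ e^{-\sigma\theta/2}\mathcal{U}_\theta\beta\big).
\]
It satisfies $\mathcal{D}_\theta^*S\mathcal{D}_\theta=S$, and it sends $(n,v,E)$ to $\mathcal{U}_\theta(e^{(\sigma/2-1)\theta}n,e^{-\sigma\theta/2}v,e^{\sigma\theta/2}E)$. Writing $\A_\theta=\mathcal{D}_\theta^*\A\mathcal{D}_\theta$, we therefore have
\begin{equation}\label{Atheta}
(\A_\theta w,w)=(\mathbb{A}_\theta y,y)+e^{\sigma\theta}\|E\|^2,\qquad
\mathbb{A}_\theta(x)=\begin{pmatrix}e^{(\sigma-2)\theta}h'(\bar\rho)&e^{-\theta}\bar u^t\\e^{-\theta}\bar u&e^{-\sigma\theta}\bar\rho I_3\end{pmatrix}(e^\theta x).
\end{equation}
By \eqref{bg-decay}, $(x\cdot\nabla)^jV$ tends to zero at infinity for $j\le2$. So $\A_\theta$ is $C^2$ in $\theta$ in the operator norm. Put
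\[
\C=-\p_\theta\A_\theta|_{\theta=0},\qquad\C_1=\p_\theta(\mathcal{D}_\theta^*\C\mathcal{D}_\theta)|_{\theta=0}=-\p_\theta^2\A_\theta|_{\theta=0}.
\]
Both are bounded and self-adjoint, and
\begin{equation}\label{commutator}
(\C w,w)=(\mathbb{B}_\sigma y,y)-\sigma\|E\|^2,\qquad
\mathbb{B}_\sigma=\begin{pmatrix}(2-\sigma)h'(\bar\rho)&\bar u^t\\\bar u&\sigma\bar\rho I_3\end{pmatrix}-x\cdot\nabla\mathbb{A}.
\end{equation}

\begin{lemma}\label{lem-mourre}
The estimate
\begin{equation}\label{lap}
\|\jp{x}^{-1}\G(\la)\jp{x}^{-1}\|_{L^2\to L^2}\le C\jp{\la}^2,\qquad\Re\la>0,
\end{equation}
holds in each of the following cases.
\begin{itemize}
\item[(a)] The background flow satisfies $\mathbb{B}_\sigma\ge c_1I$ in $\R^3$ for some $\sigma\in[0,1]$ and $c_1>0$, and $|\la|\ge\la_*$. Here $\la_*\ge1$ depends only on $c_1$ and on an upper bound for $|\mathbb{A}|+|x\cdot\nabla\mathbb{A}|$.
\item[(b)] The background flow is the equilibrium of a repulsive ion density, and $\la$ stays in a bounded set.
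\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lem-A}(i), $\|\G(\la)\|\le2/c_0$ for $|\la|\le c_0/2$. So in case (b) we may assume that $|z|$ lies between two positive constants. In that case we take $\sigma=0$. Define
\[
\M_\tau=z\A-S+i\tau\C\quad(\tau\ge0),\qquad
|w|_*=\begin{cases}\|w\|&\text{in case (a)},\\ \||D|\jp{D}^{-1}w\|&\text{in case (b)}.\end{cases}
\]
Applying Hardy's inequality to the low frequencies of $f$ gives, in both cases,
\begin{equation}\label{hardy}
\|\jp{x}^{-1}f\|\le C|f|_*\le C\|f\| .
\end{equation}

{\bf Step 1.} We claim that there is $c_2\in(0,1]$ such that, for $0<\tau\le c_2|z|$,
\begin{gather}
|w|_*^2\le C\big((\C w,w)+\min\{\|\M_\tau w\|^2,\|\M_\tau^*w\|^2\}\cdot C\big),\label{claim1}\\
|(\C_1w,w')|\le C|w|_*|w'|_* .\label{claim2}
\end{gather}
The arguments for $\M_\tau$ and $\M_\tau^*$ are the same, so we give the first.

In case (a), \eqref{claim2} is the boundedness of $\C_1$. By \eqref{commutator},
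\[
(\C w,w)\ge c_1\|w\|^2-(c_1+1)\|Sw\|^2,\qquad\|Sw\|\le|z|(\|\A\|+\|\C\|)\|w\|+\|\M_\tau w\| .
\]
This gives \eqref{claim1} when $|z|\le1/\la_*$, with $\la_*$ as stated.

In case (b), $\bar u=0$ and $\sigma=0$. By \eqref{Atheta},
\[
(\C_1w,w')=-\big(\big[(x\cdot\nabla-2)^2h'(\bar\rho)\big]n,n'\big)-\big(\big[(x\cdot\nabla)^2\bar\rho\big]v,v'\big).
\]
Here $\|n\|=|\alpha|_*$ and $|v|_*=|\beta|_*$, and $\bar\rho-1$ decays rapidly. So \eqref{hardy} gives \eqref{claim2}. The repulsivity conditions \eqref{repulsive} give $(\C w,w)\ge c\|n\|^2$.

It remains to estimate $\beta$. The second component of $\M_\tau w$ yields
\[
z\,(R^*\bar\rho R)\beta=i\jp{D}^{-1}\alpha+(\M_\tau w)_2+i\tau R^*(x\cdot\nabla\bar\rho)R\beta .
\]
The operator $R^*\bar\rho R$ is invertible on $L^2$. Its inverse is also bounded for the norm $|\cdot|_*$, by \eqref{hardy} and the identity
\[
(R^*\bar\rho R)^{-1}=I-(R^*\bar\rho R)^{-1}R^*(\bar\rho-1)R .
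\]
Hence $|\beta|_*\le C(\|n\|+\|\M_\tau w\|+\tau|\beta|_*)$. For small $c_2$ this proves \eqref{claim1}.

\medskip
{\bf Step 2.} The positivity of the energy gives
\begin{equation}\label{dissipative}
\Im(\M_\tau w,w)=(\Im z)(\A w,w)+\tau(\C w,w)\ge\tau(\C w,w).
\end{equation}
The operator $\M_\tau$ is invertible for $0\le\tau\le c_2|z|$. Indeed, its imaginary part is coercive if $\tau=0$, and for all $\tau$ in case (b). In case (a) with $\tau>0$, \eqref{claim1} and \eqref{dissipative} bound both $\M_\tau$ and $\M_\tau^*$ from below.

Let $G_\tau=\M_\tau^{-1}$. Take a Schwartz function $f$ with $\|f\|_{H^1_1}\le1$, and put $\varphi(\tau)=(G_\tau f,f)$. Then \eqref{claim1} and \eqref{dissipative} give
\begin{equation}\label{quadratic}
|G_\tau f|_*^2+|G_\tau^*f|_*^2\le C\big(\tau^{-1}|\varphi(\tau)|+1\big).
\end{equation}

Let $f_\theta=\mathcal{D}_{-\theta}^*f$ and $\dot f=\p_\theta f_\theta|_{\theta=0}$. Then $\dot f=-\sum_j\p_j(x_jf)+q(D)f$ for a bounded symbol $q$. By \eqref{hardy},
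\begin{equation}\label{pairing}
|(f,w)|+|(\dot f,w)|\le C|w|_*\qquad\text{for all }w\in L^2 .
\end{equation}
Differentiate the identity $\big((\mathcal{D}_\theta^*\M_\tau\mathcal{D}_\theta)^{-1}f,f\big)=(G_\tau f_\theta,f_\theta)$ at $\theta=0$. Since $S$ is invariant, we get
\[
\big(G_\tau(z\C-i\tau\C_1)G_\tau f,f\big)=(\dot f,G_\tau^*f)+(G_\tau f,\dot f).
\]
On the other hand, $\varphi'(\tau)=-i(G_\tau\C G_\tau f,f)$. Combining these with \eqref{claim2}, \eqref{quadratic} and \eqref{pairing}, we obtain
\[
|z||\varphi'|\le C\big(1+|\varphi|+\tau^{-1/2}|\varphi|^{1/2}\big),\qquad|\varphi|\le C\big(1+\tau^{-1/2}|\varphi|^{1/2}\big).
\]
Set $\tilde\varphi(r)=|z|\varphi(|z|r)$ for $0\le r\le c_2$. Since $|z|$ is bounded, these inequalities give
\[
|\tilde\varphi'(r)|\le Cr^{-1/2}(1+|\tilde\varphi(r)|),\qquad|\tilde\varphi(c_2)|\le C .
\]
Gronwall's inequality yields $|\tilde\varphi(0)|\le C$. By \eqref{pencil}, polarization and density,
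\begin{equation}\label{weaklap}
|(\G(\la)f,g)|\le C\|f\|_{H^1_1}\|g\|_{H^1_1}.
\end{equation}

{\bf Step 3.} To remove the derivatives in \eqref{weaklap}, write
\[
\G(\la)=\A^{-1}+\la\A^{-1}\J^{-1}\A^{-1}+\la^2\A^{-1}\J^{-1}\G(\la)\J^{-1}\A^{-1}.
\]
By Lemma \ref{lem-A}(ii), $\J^{-1}\A^{-1}$ maps $H^0_1$ into $H^1_1$. Its adjoint is $-\A^{-1}\J^{-1}$. So \eqref{weaklap} implies \eqref{lap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-res}]
Consider large $|\la|$ first. For the reference flow of type (I), $\mathbb{B}_1=\mathbb{A}_0$ is positive definite. For type (II), \eqref{repulsive} shows that $\mathbb{B}_\sigma$ is uniformly positive definite when $\sigma>0$ is small. By Proposition \ref{prop-flow}, $\mathbb{A}$ and $x\cdot\nabla\mathbb{A}$ depend continuously in $L^\infty$ on $(b,U)$. So for small $\delta_0$,emma \ref{lem-mourre}(a) applies to all the flows under consideration, with one common $\la_*$. This gives \eqref{H} for $|\la|\ge\la_*$.

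Now let $\Re\la>0$ and $|\la|\le\la_*$. Denote by $\Theta^0(\la)$ the operator $\Theta(\la)$ of the reference flow. Its inverse is uniformly bounded on this set. In case (I) this is because $\Theta^0=I$, and in case (II) it follows from Lemma \ref{lem-mourre}(b) and \eqref{resid}.

By \eqref{kernel}, \eqref{Gamma0} and dominated convergence, $\Gamma_0(\la)$ is bounded and norm continuous in $U$, uniformly on the same set. The operator $\tilde V$ is norm continuous in $(b,U)$, since $\jp{x}^{12/5}V$ is continuous in $L^\infty$. Hence
\[
\sup_{\Re\la>0,\ |\la|\le\la_*}\|\Theta(\la)-\Theta^0(\la)\|\to0\qquad\text{as }\delta_0\to0 .
\]
For small $\delta_0$, a Neumann series bounds $\Theta^{-1}$, and with it $\Gamma=\Theta^{-1}\Gamma_0$. Thus \eqref{H} holds for all $\Re\la>0$ with $\kappa=2$. This proves Theorem \ref{thm-res}, and therefore Theorem \ref{main}.
\end{proof}

\end{document}
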